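# Functoriality of Heegaard Floer homology over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abouzaid and Manolescu proved that Heegaard Floer homology over $\mathbb Z$ is natural under diffeomorphisms of pointed 3-manifolds. We extend this to homology-oriented 4-dimensional cobordisms, with no sign ambiguity in the maps or in the composition law. For $HF^+$, $HF^-$ and $HF^\infty$ we also remove the basepoint. Finally, we show that the Abouzaid–Manolescu orientations are those singled out by Ozsváth and Szabó.

## 1. Introduction

All manifolds are smooth, compact, connected and oriented, and 3-manifolds are closed.

### Known results

Ozsváth and Szabó [OS3] defined cobordism maps over $\mathbb Z$ up to sign. Their composition law has an undetermined sign on each term. Over $\mathbb F_2$, naturality is due to Juhász, Thurston and Zemke [JTZ]. Zemke [Z] proved functoriality over $\mathbb F_2$ and determined the role of the basepoint; see also Juhász [J].

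Gartner [G] proved naturality over $\mathbb Z$ up to sign. Abouzaid and Manolescu [AM, Theorem 1.1] removed that sign: their $\mathbb Z[U]$-modules $HF^\circ(Y,z,\mathfrak s)$, for $\circ\in\{\wedge,+,-,\infty\}$, are natural invariants of $(Y,z,\mathfrak s)$. They announce functoriality under homology-oriented cobordisms as future work. They also expect, but do not prove, that their orientations agree with those of [OS2, Theorem 10.12]. I know of no proof of either statement in the literature.

### New results

From now on $HF^\circ$ denotes the integral groups of [AM]. A *pointed cobordism* $(W,\Gamma):(Y_0,z_0)\to(Y_1,z_1)$ is a cobordism with an arc from $z_0$ to $z_1$. Homology orientations and their products are defined in §2.

**Theorem A.** A pointed cobordism with a Spin$^c$ structure $\mathfrak t$ and a homology orientation $\mathfrak o$ determines $\mathbb Z[U]$-linear maps
$$F_{W,\Gamma,\mathfrak t,\mathfrak o}:HF^\circ(Y_0,z_0,\mathfrak t|_{Y_0})\to HF^\circ(Y_1,z_1,\mathfrak t|_{Y_1})$$
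in all four flavors, with the following properties.

1. They are natural under diffeomorphisms of $(W,\Gamma,\mathfrak t,\mathfrak o)$, and they change sign when $\mathfrak o$ is reversed.
2. The mapping cylinder of $f$, with its canonical homology orientation, induces the map $f_*$ of [AM].
3. If $(W,\Gamma)=(W_1,\Gamma_1)\cup(W_2,\Gamma_2)$, then
$$F_{W_2,\Gamma_2,\mathfrak t_2,\mathfrak o_2}\circ F_{W_1,\Gamma_1,\mathfrak t_1,\mathfrak o_1}=\sum_{\mathfrak t|_{W_i}=\mathfrak t_i}F_{W,\Gamma,\mathfrak t,\mathfrak o_2\mathfrak o_1}.$$
4. The underlying chain maps reduce mod 2 to the Ozsváth–Szabó maps.

**Theorem B.** Let $\circ\in\{+,-,\infty\}$. A diffeomorphism of $(Y,z)$ that is isotopic to the identity in $\mathrm{Diff}(Y)$ acts as the identity on $HF^\circ(Y,z,\mathfrak s)$, and $F_{W,\Gamma,\mathfrak t,\mathfrak o}$ is independent of $\Gamma$. Hence $HF^\circ(Y,\mathfrak s)$ is a natural invariant of the unpointed pair $(Y,\mathfrak s)$, and Theorem A holds without basepoints or arcs.

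For $\widehat{HF}$ this fails already mod 2 [Z, Corollary E].

**Theorem C.** For every $Y$ and every torsion $\mathfrak s$, the orientation system of [AM] is equivalent to that of [OS2, Theorem 10.12]. That is, the totally twisted group $\underline{HF}^\infty(Y,\mathfrak s)$ is $\mathbb Z[U,U^{-1}]$ with trivial $H^1(Y;\mathbb Z)$-action.

### Method and inputs

We follow the handle-by-handle construction of [OS3], with Zemke's versions of the 1-handle, 3-handle and free-stabilization maps. We use the results of [AM], including its naturality theorem. We also use the sign-free results on handle moves and moduli spaces that underlie the mod 2 theory. These are stated where needed.

There are two main new ingredients. First, we identify the correction line of [AM] with an orientation line for linear Lagrangians in $H_1(\Sigma;\mathbb R)$, and show that multiplying such lines requires exactly a homology orientation (§4). Second, we compute the signs in neck stretching using charts in which the degenerating curves converge smoothly (§6).

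Diagrams are taken strongly admissible for the Spin$^c$ structures in question, as in [OS1, OS3]. We prove identities on $CF^-$ up to $\mathbb Z[U]$-linear homotopy, which gives all four flavors. Lines are $\mathbb Z/2$-graded and obey the Koszul rule. We do not distinguish a real line from the infinite cyclic group generated by its orientations.

## 2. Homology orientations

In §§2–7, singular homology has real coefficients.

Given $W:Y_0\to Y_1$, choose a maximal subspace $\hat E\subset H_2(W)$ on which the intersection form is nonnegative. It contains the radical, which is the image of $H_2(\partial W)$. Modulo the radical, such subspaces are the graphs of maps of norm at most 1 from a maximal positive subspace to its orthogonal complement. So the choice is contractible.

Let $E$ be the image of $\hat E$ in $H_2(W,Y_0)$, and put
$$\Lambda(W)=\det E\otimes(\det H_3(W,Y_0))^{-1}.$$
A *homology orientation* is a generator $\mathfrak o$ of $\Lambda(W)$. We write $|\mathfrak o|$ for its parity. By the exact sequence
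$$0\to H_3(W,Y_0)\to H^1(W)\to H^1(Y_1)\to E\to H^+(W)\to0,$$
this is equivalent to an orientation of $H^1(W)\oplus H^+(W)\oplus H^1(Y_1)$, as in [KM].

**Products.** Let $W=W_1\cup_{Y_1}W_2$, and let $\hat E$ be the sum of the images of $\hat E_1$ and $\hat E_2$. This subspace is maximal. Indeed, a nonnegative subspace containing it contains the isotropic image of $H_2(Y_1)$, and so is orthogonal to that image. By Mayer–Vietoris it comes from $H_2(W_1)\oplus H_2(W_2)$, where $\hat E_1\oplus\hat E_2$ is maximal.

Let $C(W)\subset C_*(W,Y_0)$ consist of the chains of degree at least 3 and the 2-cycles with class in $E$. Then $\Lambda(W)=\det H_*(C(W))$. The space $E$ maps onto $E_2\subset H_2(W,W_1)$. Its preimage in $H_2(W_1,Y_0)$ is $E_1$, because $E_1$ contains the image of $H_2(Y_1)$. Hence, by excision, $C(W)/C(W_1)$ is quasi-isomorphic to $C(W_2)$. Taking determinants [KnM] gives
$$\Lambda(W_2)\otimes\Lambda(W_1)\to\Lambda(W),\qquad \mathfrak o_2\otimes\mathfrak o_1\mapsto\mathfrak o_2\mathfrak o_1 .$$
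This product is associative, since a triple composite gives a three-step filtration of $C(W)$.

We need the following cases.

* For a mapping cylinder or a 1-handle, $\Lambda(W)=\mathbb Z$.
* For a 3-handle, $\Lambda(W)$ is odd, and a generator is an orientation of the attaching sphere.
* For 2-handles, let $N$ be the image of $H_2(W)$ in $H_2(W,Y_0)$, with intersection form $Q$. Then $\Lambda(W)=\det E$, with $E\subset N$ maximal nonnegative. For two successive links, the product is $\mathfrak o_2\wedge\mathfrak o_1$, formed using $0\to E_1\to E\to E_2\to0$.
* Suppose two attachments are disjoint and one is a 1- or 3-handle. Neither changes the spaces $E$ and $H_3$ of the other, and those of the union are the direct sums. So the two orders of attachment give
$$\mathfrak o'\mathfrak o=(-1)^{|\mathfrak o||\mathfrak o'|}\,\mathfrak o\,\mathfrak o'.\tag{2.1}$$

## 3. Orientation lines

### 3.1. Generalities

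We recall the formalism of [S, §11] and [AM, §3]. A *brane* is an oriented real vector space with a Pin structure. A perfect pairing $p:A\times B\to\mathbb R$ of branes makes $A$ and $B$ transverse Lagrangians in $A\oplus B$.

The orientation line $o(p)=o(A,B)$ is the determinant line of the Cauchy–Riemann operator on a capped half-strip, with boundary condition a path of branes from $A$ to $B$. These lines form a local system over the space of perfect pairings. The line $o(p)$ is even exactly when $\det p>0$.

For three pairwise transverse branes, let $D$ be the Cauchy–Riemann operator on the triangle with these constant boundary conditions. Gluing gives
$$\det D\otimes o(A,B)\otimes o(B,C)\xrightarrow{\cong}o(A,C).\tag{3.1}$$
Gluing is continuous, associative, and compatible with direct sums. It is unchanged if all orientations are reversed. The signs of holomorphic polygons are defined by the same gluing, and the resulting product on Floer homology is associative. We write products by juxtaposition. We do the same for (3.1) when $D$ is invertible.

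The *short path* from $A$ to $B$ rotates counterclockwise through angles less than $\pi$. Its operator is invertible. So if $o(p)$ is even, a generator is an isomorphism of Pin structures covering the holonomy $\tau_p:A\to B$ of the short path.

A triple of lines at angles $0<\vartheta_1<\vartheta_2<\pi$ has invertible $D$. We call direct sums of such triples *unobstructed*. For the other cyclic order, $D$ is injective of index $-1$.

**Lemma 3.1.** Let $(A,B,C)$ be unobstructed with $o(A,B)$ even. Multiplication by a generator of $o(A,B)$ is parallel transport $o(B,C)\to o(A,C)$ along the short path, using the Pin isomorphism represented by that generator. The same holds for multiplication on the right.

*Proof.* Glue the invertible cap into the invertible triangle. The result is a strip with $C$ on one side and the short path on the other. This path stays transverse to $C$. As it is shrunk to a point, the operator remains a sum of rank-one operators of index zero on a disk, and these are invertible. So the gluing map is parallel transport. ∎

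### 3.2. The correction line

Let $V=H_1(\Sigma)$, with intersection form $\omega$ and a compatible complex structure $i$. Let $A,B,C\subset V$ be the spans of attaching sets $\alpha,\beta,\gamma$. They are also the tangent spaces of the Heegaard tori.

A generator $x\in\mathbb T_\alpha\cap\mathbb T_\beta$ gives a pairing $p_x$ on $A\times B$. In bases of oriented curves, $p_x$ is the signed permutation matrix of local intersection signs. The preliminary complex of [AM] is $CF_{\rm pre}=\bigoplus_x o(p_x)[U]$.

Put $I=A\cap B$. Let $\mathcal P(A,B)$ be the set of pairings $p$ such that

1. $p(v,v)>0$ for all nonzero $v\in I$;
2. the Schur complement of $p|_{I\times I}$, a pairing on $A/I\times B/I$, is joined to $\omega$ by a straight segment of perfect pairings.

In block coordinates, $\mathcal P(A,B)$ is the product of a convex set, a vector space and a star-shaped set. It is therefore contractible, and we may define
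$$\ell(A,B)=o(p),\qquad p\in\mathcal P(A,B).$$
For small $\epsilon>0$, the pairing $\omega(\cdot,e^{i\epsilon}\cdot)$ lies in $\mathcal P(A,B)$. The line $\ell(B,B)$ has a canonical generator $1$.

*Whenever $A$ is present, we orient every other Lagrangian $B$ so that $\ell(A,B)$ is even.* The isomorphism $\tau_{A,B}$ that defines the canonical coupled Spin structure in [AM, §2.3] is the identity on $I$ and is given by $\omega$ on its complement. So it is $\tau_p$ for some $p\in\mathcal P(A,B)$. Thus our coupled orientation is that of [AM], our $\ell(A,B)$ is the line of [AM, §4.3], and their complex is
$$CF(\alpha,\beta)=\operatorname{Hom}\big(\ell(A,B),CF_{\rm pre}(\alpha,\beta)\big).$$

A generator of $\operatorname{Hom}(\ell(A,B),o(p_x))$ is represented by a path with holonomy $h$, an orientation of its determinant line, and a lift of $\tau_{A,B}^{-1}h$ to the Spin cover of $GL^+(A)$. This description involves no choice of branes, and neither do the resulting direct sum isomorphisms.

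### 3.3. Canonical generators

Call $(\beta,\gamma)$ *standard* if it satisfies these conditions for some $k$:

* $\beta_j$ and $\gamma_j$ meet once for $j\le k$;
* for $j>k$ they are small exact translates meeting twice;
* there are no other intersections.

Call $(\beta,\beta')$ *elementary* if $\beta'$ is a small exact translate of $\beta$, except that one curve may be handleslid once, or slid across a torus summand by two handleslides. We require $|\beta_j\cap\beta'_l|=2\delta_{jl}$, as usual.

For a standard pair, orient the curves so that the top generator has pairing matrix $1$. Writing $E_{jl}$ for a matrix unit, we have
$$1+sE_{jl}\in\mathcal P(B,C)\qquad(j\ne l,\ |s|\le1).\tag{3.2}$$
Indeed, the $I\times I$ block has positive symmetric part, and the Schur complement is unipotent.

Hence the top generator $x$ of a standard or elementary pair has $p_x\in\mathcal P$. Whenever $p_x\in\mathcal P(B,C)$, there is a tautological isomorphism
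$$\Theta_{\beta\gamma}:\ell(B,C)\to o(p_x).$$
For a standard pair its image consists of cycles, because the two thin bigons between translates have opposite signs [AM, §3.7].

For an elementary pair, $\Theta_{\beta\beta'}(1)$ is the Pin isomorphism obtained by lifting the straight path from the identity to the shear $\beta_j\mapsto\beta'_j$. This is the generator that [AM] obtains by matching ordered, oriented curves. The transition map for an elementary pair is multiplication by this generator [AM, §§4.8, 5.3]. The stabilization map $\mathrm{St}$ is the tensor product with $\Theta$ for the genus-one diagram of $S^3$ [AM, §4.9].

## 4. The linear triangle

Let $W$ be the trace of surgery on a framed link $L\subset Y$ with $k$ components. Let $(\Sigma,\alpha,\beta,\gamma,z)$ be subordinate to a bouquet for $L$ [OS3, §4]. Thus $(\beta,\gamma)$ is standard, and for $j\le k$ the curves $\beta_j$ and $\gamma_j$ are the meridians and framing longitudes.

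Put $I=B\cap C$ and $H=C/I=H_2(W,Y)$. Then $I^\omega/I=H\oplus H^*$, with $B/I=H^*$ and
$$\omega((h,\eta),(h',\eta'))=\eta'(h)-\eta(h').$$
The image of $A\cap I^\omega$ consists of the peripheral classes that die in the link exterior. Since $\Sigma$ is oriented as the boundary of the $\alpha$-handlebody, this image is
$$\{(h,\eta):h\in N,\ \eta|_N=-Q(h,\cdot)\}.$$

For any Lagrangian $A'$, there is a symplectic splitting
$$V=(H\oplus H^*)\oplus V_2,\qquad I\subset V_2,\tag{4.1}$$
under which $A'$, $B$ and $C$ all split. To get one, choose a complement of $I$ in $I^\omega$ that contains a complement of $A'\cap I$ in $A'\cap I^\omega$.

Let $A_\epsilon=e^{-i\epsilon}A$ for small $\epsilon>0$. It is transverse to $B$ and $C$. So its reduction to $H\oplus H^*$ is the graph of $-R$, for a nondegenerate symmetric form $R$ on $H$.

**Lemma 4.1.** Every maximal $Q$-nonnegative subspace $E\subset N$ is a maximal $R$-positive subspace of $H$.

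*Proof.* Lift a nonzero $h\in N$ to $a\in A\cap I^\omega$, and let $a'\in A_\epsilon$ satisfy $a'-a\in B$. Decompose $(A,B)$ unitarily as $\bigoplus(\mathbb R,e^{i\vartheta_j}\mathbb R)$ with $0\le\vartheta_j<\pi$. Then
$$R(h,h)-Q(h,h)=\omega(a',a)=\sum_j\frac{\sin\vartheta_j\,\sin\epsilon}{\sin(\vartheta_j+\epsilon)}\,a_j^2 .$$
This is positive because $a\notin B$. So $E$ is $R$-positive.

The signature of $R$ does not depend on $i$, by connectedness of the space of compatible complex structures. Choose $i$ to respect (4.1) for $A$, with $iH=H^*$. Then
$$R=\tan(\arctan Q+\epsilon)\oplus(-\cot\epsilon)\quad\text{on }N\oplus N^\perp,$$
and its positive index is $\dim E$. ∎

Let $D$ be the operator of the triple $(A_\epsilon,B,e^{i\delta}C)$, with $0<\delta\ll\epsilon$. Apply (4.1) to $A_\epsilon$. The $V_2$ summand is unobstructed. A basis diagonalizing $R$, with $R(e,e)=\pm1$, splits the rest into the triples
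$$(\mathbb R(e\mp e^*),\ \mathbb Re^*,\ \mathbb Re).$$
The triple is unobstructed if $R(e,e)=-1$. If $R(e,e)=1$, its operator is a fixed model $D_+$ with one-dimensional cokernel.

Fix a generator $\kappa$ of $\det D_+$ once and for all. If $e_1,\dots,e_n$ are the positive basis vectors, send $e_1\wedge\dots\wedge e_n$ to $\kappa^{\otimes n}\in\det D$. This is independent of the basis, because $O(n)$ acts on the cokernel by its standard representation and the other choices are contractible. By Lemma 4.1 we obtain $\Lambda(W)\cong\det D$, and (3.1) becomes
$$m:\Lambda(W)\otimes\ell(A,B)\otimes\ell(B,C)\xrightarrow{\cong}\ell(A,C).$$
The map $m$ depends only on $(V,A,B,C)$ and is compatible with direct sums. Note that $\ell(B,C)$ has the parity of $\Lambda(W)$.

Now let $L=L_1\sqcup L_2$, so that $H=H_1\oplus H_2$. Let $B_0=B$ and $B_2=C$. Let $B_1$ be the Lagrangian for surgery on $L_1$ alone, so $B_1/I=H_1\oplus H_2^*$. The triple $(B_0,e^{i\delta}B_1,e^{2i\delta}B_2)$ is unobstructed.

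**Proposition 4.2.** For $a\in\ell(A,B_0)$, $b\in\ell(B_0,B_1)$ and $b'\in\ell(B_1,B_2)$,
$$m(\mathfrak o_2,m(\mathfrak o_1,a,b),b')=m(\mathfrak o_2\mathfrak o_1,a,bb').$$

*Proof.* The forms for the two steps are $R_1=R|_{H_1}$ and its Schur complement $R_2$ on $H/H_1$. Choose $0\to E_1\to E\to E_2\to0$ as in §2. By Lemma 4.1, these spaces are maximal positive for $R_1$, $R$ and $R_2$ respectively.

Let $e\mapsto\tilde e$ be the lift of $H/H_1$ that is $R$-orthogonal to $H_1$. Then
$$E=E_1\oplus\{\tilde e+\varphi(e):e\in E_2\},$$
where $\varphi$ takes values in the negative definite space $E_1^\perp\subset H_1$. Scaling $\varphi$ to zero keeps $E$ positive. So $\mathfrak o_2\mathfrak o_1$ is the orientation $\mathfrak o_2\wedge\mathfrak o_1$ of $\tilde E_2\oplus E_1$.

The assertion now involves only $R$. It is unchanged under deformations that keep $R$ and $R_1$ nondegenerate. Deform $R$ by block unipotent changes of basis to $R_1\oplus R_2$, and diagonalize both blocks.

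The quadruple is now a direct sum of quadruples of lines. Both sides respect direct sums, so it suffices to treat one summand. In each summand, two consecutive $B_j$ differ by a small counterclockwise rotation. By Lemma 3.1, multiplication by the corresponding even generator is parallel transport. The identity then says that $m$, for the remaining triple, commutes with parallel transport. This holds by continuity. ∎

## 5. Two-handles

For $\xi\in CF(\alpha,\beta)$, define $F_{L,\mathfrak t,\mathfrak o}(\xi)\in CF(\alpha,\gamma)$ by
$$F_{L,\mathfrak t,\mathfrak o}(\xi)\big(m(\mathfrak o,a,b)\big)=\xi(a)\,\Theta_{\beta\gamma}(b),\tag{5.1}$$
counting triangles in the class $\mathfrak t$. This is a graded chain map of parity $|\mathfrak o|$. It does not depend on the branes, because each ingredient is natural under Pin isomorphisms and under reversal of all orientations.

**Proposition 5.1.** The induced map $HF^\circ(Y)\to HF^\circ(Y(L))$ is independent of the triple and the bouquet. It is natural under diffeomorphisms and invariant under handleslides of $L$.

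*Proof.* Naturality under diffeomorphisms of triples is clear. By [OS3, §4] and [J], it remains to consider the following moves.

* **(M1)** Ambient isotopy, change of $\alpha$ or of the almost complex structure, and stabilization.
* **(M2)** A slide of $\beta_j$ over $\beta_l$, or of $\gamma_j$ over $\gamma_l$, with $j\le k<l$.
* **(M3)** Simultaneous slides of $\beta_j$ over $\beta_l$ and $\gamma_j$ over $\gamma_l$, with $j,l>k$.
* **(M4)** A slide of a parallel pair $\beta_j,\gamma_j$ across the torus summand containing $\beta_l\cup\gamma_l$, with $l\le k<j$. This changes the bouquet.
* **(M5)** Simultaneous slides of $\gamma_j$ over $\gamma_l$ and $\beta_l$ over $\beta_j$, with $j,l\le k$. This is a handleslide of $L$.

The pair $(\beta,\gamma)$ can be kept standard after each move. For a fixed bouquet, compressing $\beta_{k+1},\dots,\beta_g$ gives the boundary of its exterior. A move (M2) occurs whenever a scar of this compression crosses a meridian or longitude.

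Stabilization is treated in Corollary 6.2. The rest of (M1) follows from the naturality theorem of [AM], since continuation maps and left multiplications commute with right multiplication.

Each other move produces a standard pair $(\beta',\gamma')$ with $(\beta,\beta')$ and $(\gamma,\gamma')$ elementary. The spaces $A,B,C$ do not change, so neither does $m$. By associativity, it suffices to prove
$$\Theta_{\beta\gamma}(b)\,\Theta_{\gamma\gamma'}(1)=\Theta_{\beta\gamma'}(b)=\Theta_{\beta\beta'}(1)\,\Theta_{\beta'\gamma'}(b).\tag{5.2}$$

Place the four $j$th curves through one point $x_j$, with slopes increasing along both $\beta,\gamma,\gamma'$ and $\beta,\beta',\gamma'$. Then $x=(x_j)$ is the top generator of each pair in (5.2).

In either triple, the periodic domains are spanned by the thin domains and the domain of the slide. They have index zero, and every nonzero one has a negative coefficient. By grading and positivity, only the constant triangle at $x$ contributes. After a small perturbation it is the usual product of small triangles.

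By Lemma 3.1, multiplication by the elementary generator is parallel transport along the pairings obtained by composing the standard pairing with the straight path of shears. This path lies in $\mathcal P(B,C)$ by (3.2), and it ends at the pairing $p_x$ of $(\beta,\gamma')$. So $\Theta_{\beta\gamma'}$ is defined, and both equalities hold. ∎

**Proposition 5.2.** For $L=L_1\sqcup L_2$,
$$F_{L_2,\mathfrak t_2,\mathfrak o_2}\circ F_{L_1,\mathfrak t_1,\mathfrak o_1}=\sum_{\mathfrak t}F_{L,\mathfrak t,\mathfrak o_2\mathfrak o_1},$$
where $\mathfrak t$ runs over the structures restricting to $\mathfrak t_1$ and $\mathfrak t_2$.

*Proof.* Use the usual quadruple $(\alpha,\beta,\gamma,\delta)$, with spans $A,B_0,B_1,B_2$. Place $\beta_j,\gamma_j,\delta_j$ through one point $x_j$, with increasing slopes. As above, only the constant triangle contributes to the product of top generators.

The tangent lines at $x_j$ deform to the $j$th summand of the perturbed triple $(B_0,B_1,B_2)$. Throughout this deformation, all three pairings are diagonal with constant signs. Therefore
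$$\Theta_{\beta\gamma}(b)\,\Theta_{\gamma\delta}(b')=\Theta_{\beta\delta}(bb').$$
Now apply Proposition 4.2 and associativity of triangle maps. Associativity holds separately for each Spin$^c$ orbit of quadrilaterals [OS1, §8], and strong admissibility makes the sum finite. ∎

## 6. Signs in neck stretching

We use both the symmetric product and Lipshitz's cylindrical model [L]. As in [AM, §5.4], the sign of a cylindrical curve is that of the corresponding map to the symmetric product. Let $\Delta$ be the strip or the triangle.

We enlarge a diagram or triple on $\Sigma$ in one of three ways.

* **Tube.** Attach $\mathbb C\cup\{\infty\}$ by two necks, joining $0$ to $p_1\in\Sigma$ and $\infty$ to $p_2\in\Sigma$. Add to each attaching set a small exact perturbation of the unit circle $c$. Any two meet in points $\theta^+$ and $\theta^-$, and we put $|\theta^+|=0$, $|\theta^-|=1$.
* **Cap.** Do the same with only the neck at $0$. The point $\infty$ becomes a second basepoint $w$.
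* **Torus.** Attach a torus $T$ by one neck, joining $0\in T$ to $p_1$. The new curves are translates of two curves $c,d$ that meet once, and both occur.

The line at $\theta^+$ has a canonical generator. A generator at $\theta^-$ corresponds to an orientation of $c$ [AM, §3.7], which we fix. We write $x\theta$ for $x\otimes\theta$.

For generic $p_j$, a rigid polygon $u$ on $\Sigma$ passes through $p_j$ transversely, over a finite set $\mathbf d_j\subset\operatorname{int}\Delta$, with $\mathbf d_1\cap\mathbf d_2=\emptyset$. Put $\mathbf d_2=\emptyset$ if there is only one neck.

We use the following sign-free facts about long necks. They are established in the proofs of the corresponding mod 2 statements.

**(N1) Tube or cap** ([Z, §§6, 8], using the gluing theory of [L]). Put $e=|\theta_{\rm out}|-\sum|\theta_{\rm in}|+2n_w$, with $n_w=0$ for a tube. The index of a class is the index of its $\Sigma$-part plus $e$. If $e>0$, the only rigid polygons are the two thin bigons. If $e=0$, rigid polygons correspond bijectively to regular pairs $(u,v)$. Here $u$ is rigid on $\Sigma$, and $v$ is a polygon on the sphere with zeros $\mathbf d_1$ and poles $\mathbf d_2$.

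**(N2) Torus** ([OS1, §10], [OS2, Theorem 9.4]). Let $v$ be the constant strip or the small triangle in $T\setminus\{0\}$. Rigid polygons whose corners on $T$ are those of $v$ correspond bijectively to rigid polygons $u$ on $\Sigma$.

In (N1) and (N2), as the necks lengthen, the polygon converges to $u\times v$ away from $\mathbf d_1\cup\mathbf d_2$, without breaking at the ends.

**(N3) Changing necks** ([Z, §§6, 8]). With one or several pieces attached, consider the continuation map between two choices of sufficiently long necks. In its components that do not decrease the number of $\theta^-$ factors, only constant strips contribute. This also applies when a tube with adjacent feet is viewed as a torus summand.

**Proposition 6.1.** Write $\equiv$ for equality modulo terms in $\theta^+$. For a tube,
$$\partial(x\theta^+)=(\partial x)\theta^+,\qquad \partial(x\theta^-)\equiv-(\partial x)\theta^-,$$
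$$(x\theta^+)(y\theta^+)=(xy)\theta^+,$$
$$(x\theta^+)(y\theta^-)\equiv(xy)\theta^-,\qquad (x\theta^-)(y\theta^+)\equiv(-1)^{|y|}(xy)\theta^- .$$
The two equalities also hold for a cap. For a torus, the polygon corresponding to $u$ has the sign of the product $u\times v$.

*Proof. Step 1: the linearized operators converge.* Write a neck as $\{rs=t\}$, where $r$ is a coordinate on $\Sigma$, $s$ is a coordinate on the attached piece, and $t\to0$. Let $u_t$ be the polygon corresponding to $(u,v)$.

Let $\Delta'$ be a small disk around a point of $\mathbf d_j$. Over $\Delta'$, exactly two points of the divisor $u_t$ lie in the neck region. In the torus case we include $T$ in this region. The complex structure there is integrable, and the other points converge.

For a tube or cap, use the following holomorphic coordinates on the second symmetric product of the neck:
$$X=r_1+r_2,\qquad Z=t/(r_1r_2).$$
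On $\partial\Delta'$ we may order the points so that $r_1\to r(u)$ and $s_2\to s(v)$. There
$$X=r_1+t/s_2\to r(u),\qquad Z=s_2/r_1\to s(v)/r(u).$$
By the maximum principle, $(X,Z)\circ u_t$ converges smoothly on all of $\Delta'$ to a map into $\mathbb C\times\mathbb C^*$. The coordinate changes along $\partial\Delta'$ converge too.

So the pulled-back tangent bundles and the linearized operators converge. The limit operator is triangular. Its quotient is $D_u$, through the coordinate $X$. Its subbundle is spanned over $\Delta'$ by $Z\partial_Z=s\partial_s$. The operator on this subbundle is therefore the linearization $D'_v$ at $v$ with zeros and poles fixed, which is invertible.

Scaling the off-diagonal term to zero preserves surjectivity. Hence $u_t$ has the sign determined by $D_u\oplus D'_v$.

For a torus, take $s$ to be the flat coordinate, so that the region is $T\setminus\{|s|\le t\}$. Let $\zeta$ be the Weierstrass zeta function, and put
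$$\sigma=s_1+s_2,\qquad X=t\big(\zeta(s_1)+\zeta(\sigma-s_1)\big),$$
with $\sigma$ lifted locally to $\mathbb C$. For $\sigma\neq0$ in $T$, the function $s\mapsto\zeta(s)+\zeta(\sigma-s)$ is elliptic of degree two and invariant under $s\mapsto\sigma-s$. So $(X,\sigma)$ is a holomorphic chart.

On $\partial\Delta'$ we have $(X,\sigma)\circ u_t\to(r(u),v)$. By the maximum principle this holds on all of $\Delta'$. Since $v$ avoids $0$, the map $u_t$ stays in the chart. Thus the operators converge to $D_u\oplus D_v$, which proves the torus statement.

*Step 2: the count on the sphere.* Fix $u$, and count the maps $v$ with the signs of $D'_v$.

This count is invariant under deformation of the almost complex structure on the sphere. A sphere bubble would force $\mathbf d_1\cap\mathbf d_2\ne\emptyset$. A disk bubble, or a broken-off strip through $0$ or $\infty$, would force a point of some $\mathbf d_j$ out of the interior of $\Delta$. Breakings of thin bigons cancel in pairs. We may therefore use the standard structure.

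Let $b$ be a quotient of Blaschke products with zeros $\mathbf d_1$ and poles $\mathbf d_2$. Then $v/b$ maps to $\mathbb C^*=T^*S^1$. Since $|b|=1$ on $\partial\Delta$, its boundary conditions are rotated copies of the given curves. In particular, they form a moving family of exact graphs. Rotations preserve the Lie group Pin structure, so this identification preserves signs.

Consider all moving families of exact graphs whose difference at each corner is a Morse function with two critical points. This space is connected. Exactness excludes bubbling, and breakings again cancel, so the count is constant on it.

We may thus use nonmoving curves. For strips, the only solution is constant and counts $+1$. In each of the three triangle cases, we can choose the curves so that the three corners coincide. By exactness the constant triangle is the only solution. By Lemma 3.1 it gives
$$\theta^+\theta^+=\theta^+,\qquad\theta^+\theta^-=\theta^-\theta^+=\theta^-.$$

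Finally, the two thin bigons in (N1) cancel. The displayed signs are the Koszul signs for moving $\theta^-$ past $y$ or past the translation line. ∎

**The correction lines.** For a torus, $V$ and its Lagrangians are direct sums. For a tube, each new Lagrangian $A'$ contains $c$, with $A'/\mathbb Rc=A$. A class dual to $c$ splits all of them simultaneously.

More generally, a pairing $p'$ on $A'\times B'$ with $p'(c,c)\ne0$ splits canonically as $p\oplus p'|_c$, where $p$ is the Schur complement. Splittings form an affine space, so we get isomorphisms
$$o(p')\cong o(p)\otimes o(p'|_c)$$
that are continuous in $p'$. If $p'\in\mathcal P(A',B')$, then $p\in\mathcal P(A,B)$. If $p'=p_{x\theta}$, then $p=p_x$.

This identifies $\ell(A',B')$ with $\ell(A,B)$, compatibly with $m$. Moreover,
$$\Theta'(b)=\Theta(b)\theta^+\quad\text{whenever the enlarged pair is standard or elementary.}\tag{6.1}$$

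**Corollary 6.2.** The map (5.1) commutes with stabilization of the triple.

*Proof.* The added torus carries $(d,c,c')$, with $c'$ a translate of $c$. All its corners are even. By Lemma 3.1, both its small triangle and its linear triangle act by parallel transport. Apply Proposition 6.1 and the compatibility of $m$ with direct sums. ∎

## 7. One- and three-handles, and the proof of Theorem A

For a 1-handle, choose a diagram containing its feet $p_1,p_2$, attach a tube, and put
$$G^+(x)=x\theta^+ .$$
This is the map for the canonical homology orientation.

For a 3-handle along a nonseparating sphere $S$, choose a diagram with a tube such that $S\cap\Sigma=c$. A homology orientation $\mathfrak o$ orients $S$. It therefore orients $c$, as the boundary of the half of $S$ in the $\alpha$-handlebody. Using this orientation, put
$$G^-_{\mathfrak o}(x\theta^+)=0,\qquad G^-_{\mathfrak o}(x\theta^-)=\varepsilon x .$$
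Here $\varepsilon$ is a universal sign, fixed in Lemma 7.3. Both are graded chain maps by Proposition 6.1.

**Lemma 7.1.** The maps $G^\pm$ commute with the transition maps of [AM] and with diffeomorphisms.

*Proof.* Diffeomorphisms are immediate. Changes of neck length and stabilizations follow from (N3), since the stabilization generator is even.

The remaining moves are handleslides away from $p_1,p_2$ and isotopies of curves. We can decompose these into elementary pairs, absorbing changes of almost complex structure. Each enlarged pair is again elementary. In particular, an isotopy across $p_j$ becomes a handleslide over $c$.

By (6.1), the enlarged transition map is multiplication by $\Theta(1)\theta^+$. Since $\Theta(1)$ is even, Proposition 6.1 gives the claim. ∎

**Lemma 7.2.** Suppose two attachments are disjoint and at least one is a 1- or 3-handle. Then their maps commute up to $(-1)^{|\mathfrak o||\mathfrak o'|}$.

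*Proof.* For two tubes, (N3) lets us compute both composites with the same necks. The formulas commute, except that two 3-handle maps anticommute because $x\theta_1^-\theta_2^-=-x\theta_2^-\theta_1^-$.

For a tube and a link, choose a subordinate triple with $p_1,p_2$ outside the thin regions. By (6.1), the enlarged link map multiplies by $\Theta(b)\theta^+$, and $|b|$ is the parity of the link's homology orientation. Proposition 6.1 gives
$$G^+F_L=F_LG^+,\qquad G^-F_L=(-1)^{|b|}F_LG^-.\qquad∎$$

**Lemma 7.3.** There is a choice of $\varepsilon$ for which every cancelling pair of handles, with the canonical homology orientation on their union, induces the map of the cancellation diffeomorphism.

*Proof.* As in [OS3, §4], the 2-handle is described by a triple
$$(\Sigma,\alpha,\beta,\beta')\ \#\ T,$$
with $\beta'$ a translate of $\beta$. On the $\Sigma$ summand, (5.1) is the transition map. By (N3) we may stretch the torus neck. By Proposition 6.1, the composite is then the transition map tensored with the composite computed on $T$.

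For a 1–2 pair, $T$ carries $(c,c',d)$ and $\Lambda=\mathbb Z$. By Lemma 3.1, multiplication by $\theta^+$ is parallel transport, both for the small triangle and for the linear one. So the composite is $\mathrm{St}$, as required.

For a 2–3 pair, $T$ carries $(c,d,c')$. Its small triangle takes the stabilization generator to $\pm\theta^-$. There is no Koszul sign from $\Sigma$, because that generator, $\Theta_{\beta\beta'}(1)$ and the correction lines of the $\Sigma$ summand are all even. The product of homology orientations is also computed in this local model. Thus the composite is $\pm\varepsilon$ times the required map, with a sign that does not depend on $Y$ or on the handles. Choose $\varepsilon$ to make this factor $+1$. ∎

**Proof of Theorem A.** We use the following consequence of Cerf theory ([OS3, §4], [J], [Z]). A pointed cobordism is a composite of 1-handles, then 2-handles along a link, then 3-handles along nonseparating spheres, and finally a diffeomorphism. All handles are disjoint from the vertical arc. Any two such presentations are related by

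1. isotopies of attaching maps;
2. reordering disjoint 1-handles or disjoint 3-handles;
3. 2-handleslides;
4. creation or cancellation of 1–2 and 2–3 pairs.

We attach 1- and 3-handles one at a time, so their slides are included in the first two moves.

Write $\mathfrak o$ as a product of homology orientations of the pieces, and let $F_{W,\Gamma,\mathfrak t,\mathfrak o}$ be the composite of their maps. Reversing the orientation of a piece reverses its map, so the factorization does not matter. The product of homology orientations is associative, so each move can be checked on the pieces it involves.

Invariance under the first move follows from Proposition 5.1, Lemma 7.1 and the naturality theorem of [AM]. The second follows from Lemma 7.2 and (2.1). The third is Proposition 5.1.

For the fourth, split off the cancelling 2-handle by Proposition 5.2 and apply Lemma 7.3. The sum in Proposition 5.2 has a single term here, because $H^1$ of that 2-handle cobordism surjects onto $H^1$ of the level where we cut.

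So $F$ is well defined, and properties 1, 2 and 4 hold by construction.

For property 3, move the 1-handles of $W_2$ below the 2- and 3-handles of $W_1$. Then move the 2-handles of $W_2$ below the 3-handles of $W_1$. By Lemma 7.2 and (2.1), each exchange multiplies the composite map and the product orientation by the same sign. Finally, merge the two links by Proposition 5.2. ∎

## 8. Removing the basepoint

**Proof of Theorem B.** The kernel of $\pi_0\mathrm{Diff}(Y,z)\to\pi_0\mathrm{Diff}(Y)$ consists of the maps $P_\lambda$ that push $z$ around a loop $\lambda$.

*Step 1: $P_\lambda$ acts by $\pm1$.* Choose a second basepoint $w$ away from $\lambda$. Let $\mathbf C^-$ be the doubly pointed complex over $\mathbb Z[U_z,U_w]$. It is natural up to chain homotopy [AM, §§7.2–7.4]. Put
$$\mathbf C^\infty=\mathbf C^-[U_z^{-1},U_w^{-1}],\qquad \mathbf C^+=\mathbf C^\infty/\mathbf C^-.$$

Attaching a cap at $w$ gives a chain map
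$$CF^\circ(Y,z)\to\mathbf C^\circ,\qquad x\mapsto x\theta^+,$$
defined up to an overall sign by trivializing the correction lines. The proof of Lemma 7.1 applies, using the cap case of Proposition 6.1. So this map commutes up to overall sign with transition maps, and hence with diffeomorphisms fixing $z$ and $w$.

When $w$ is adjacent to $z$ in the diagram, $\mathbf C^-$ is the cone of
$$U_z-U_w:\ CF^-(Y,z)[U_w]\,\theta^-\to CF^-(Y,z)[U_w]\,\theta^+$$
by [AM, §7.2]. So our map is a quasi-isomorphism for $\circ=-$ and $\circ=\infty$. By the five lemma it is one for $\circ=+$.

The same holds with $z$ and $w$ exchanged. Thus the actions of $P_\lambda$ on $HF^\circ(Y,z,\mathfrak s)$ and $HF^\circ(Y,w,\mathfrak s)$ are conjugate up to sign. The second action is trivial, because $P_\lambda$ is isotopic to the identity relative to $w$.

*Step 2: the sign is $+$.* Attach a 1-handle to get $Y'$, with $\pi_1(Y')=\pi_1(Y)*\langle\nu\rangle$. Choose framed knots $K_1,K_2\subset Y'$, each meeting the belt sphere once, in the classes $\nu$ and $\nu\lambda^{-1}$. Each cancels the handle. Their maps $F_j:HF^\circ(Y')\to HF^\circ(Y)$ satisfy $F_jG^+=\mathrm{id}$.

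We may take $P_\nu$ to be supported away from $K_j$. After surgery on $K_1$ the loop $\nu$ becomes trivial, and after surgery on $K_2$ it becomes $\lambda$. For both 2-handle cobordisms $\Lambda=\mathbb Z$, and the Spin$^c$ extension is unique. Naturality gives
$$F_1P_\nu=F_1,\qquad F_2P_\nu=P_\lambda F_2 .$$
By Step 1, $P_\nu$ acts by a sign $\eta$. Composing both equations with $G^+$ gives $\eta\cdot\mathrm{id}=\mathrm{id}$ and $\eta\cdot\mathrm{id}=P_\lambda$. Hence $P_\lambda=\mathrm{id}$.

*Step 3: independence of the arc.* Let $Y'$ now be the level of $W$ just above its 1-handles. The map $\pi_1(Y')\to\pi_1(W)$ is onto, and homotopic arcs in a 4-manifold are isotopic. So any two arcs with the same ends differ by inserting a loop in $Y'$. By Theorem A, this inserts some $P_\lambda$ into the composite, and $P_\lambda=\mathrm{id}$.

Pushing basepoints therefore identifies the groups $HF^\circ(Y,z,\mathfrak s)$ canonically for all $z$. These identifications commute with diffeomorphism and cobordism maps. ∎

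The following consequence cannot be detected mod 2 or with maps defined only up to sign.

**Corollary 8.1.** Suppose a diffeomorphism of $W$ is the identity on $\partial W$, preserves $\mathfrak t$, and reverses $\mathfrak o$. Then $2F_{W,\mathfrak t,\mathfrak o}=0$ on $HF^+$, $HF^-$ and $HF^\infty$.

*Proof.* By Theorems A and B, $F_{W,\mathfrak t,\mathfrak o}=F_{W,\mathfrak t,-\mathfrak o}=-F_{W,\mathfrak t,\mathfrak o}$. ∎

## 9. The Ozsváth–Szabó orientation system

We use two known results.

* [OS2, Theorem 10.12]. For torsion $\mathfrak s$, exactly one equivalence class of orientation systems has $\underline{HF}^\infty(Y,\mathfrak s)\cong\mathbb Z[U,U^{-1}]$ with trivial $H^1(Y;\mathbb Z)$-action.
* [BG, §4.1]. Let $W$ be the trace of surgery on a rationally null-homologous knot, with $b^+(W)=0$. If $\mathfrak t$ is torsion on both ends, then the totally twisted map on $HF^\infty$ over $\mathbb F_2$ is an isomorphism.

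**Proof of Theorem C.** The system of [AM] differs from that of [OS2] by a character $\chi_{Y,\mathfrak s}:H^1(Y;\mathbb Z)\to\{\pm1\}$. With the signs of [AM], $\underline{HF}^\infty(Y,\mathfrak s)$ is therefore $\mathbb Z[U,U^{-1}]$, with $h$ acting by $\chi_{Y,\mathfrak s}(h)$. It suffices to show that $\chi_{Y,\mathfrak s}(h)=1$ for primitive $h$.

Let $(W,\mathfrak t)$ be as in the second result. Its twisted triangle map is defined over $\mathbb Z$ with the signs of [AM, §3.6], and it is $H^1(W;\mathbb Z)$-equivariant. Its source and target are torsion-free, and it is nonzero mod 2. Hence
$$\text{the characters of the two ends agree on }H^1(W;\mathbb Z).\tag{9.1}$$

Suppose $b_1(Y)>1$. Do surgery on a knot $K$ of infinite order in $H_1(Y;\mathbb Z)$ with $h(K)=0$, obtaining $Y'$. Then $b_1$ drops by one, and $h$ extends over the trace with primitive restriction to $Y'$.

The dual surgery $Y'\to Y$ is along a rationally null-homologous knot, and its trace has zero intersection form. Any extension of $\mathfrak s$ over this trace is torsion on $Y'$, because $H_2(Y';\mathbb Q)$ comes from the knot exterior. So (9.1) reduces the problem to $b_1(Y)=1$.

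Now let $b_1(Y)=1$. Since $\Omega_3^{SO}(S^1)=0$, there is a cobordism from $Y$ to $S^1\times S^2$ over which $h$ extends, restricting to a generator at the far end. As $h$ is primitive on both ends, we can trade the 1- and 3-handles for 2-handles by surgery on circles on which $h$ vanishes.

Thus $S^1\times S^2$ is surgery on a link in $Y$ whose components lie in $\ker h$, and so are rationally null-homologous. Its rational linking matrix is nondegenerate, since $b_1$ is unchanged. Choose a full rational flag of nondegenerate subspaces and an integral basis adapted to it. After the corresponding handleslides, all leading principal minors are nonzero.

Each successive surgery now has nonzero rational framing, so either it or its dual has $b^+=0$. Torsion Spin$^c$ structures extend over each trace and remain torsion. By (9.1), $\chi_{Y,\mathfrak s}(h)$ equals the value of the character of $S^1\times S^2$ on a generator.

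In the genus-one diagram of $S^1\times S^2$, the two bigons have opposite signs [AM, §3.7]. The twisted differential is therefore a unit times $1-e^h$, and that value is $1$. ∎
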